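# Quasi-isometric rigidity of fibred graphs of groups via random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Margolis and Nguyen proved that the class of extended admissible groups is quasi-isometrically rigid. These groups split over virtually $\mathbb Z^2$ subgroups, and their pieces have transverse fibres of rank at most one. We prove rigidity for a much larger class. Edge groups and fibres may be virtually nilpotent of any rank, adjacent fibres need not be transverse, and edge groups may be polynomially distorted. This covers large families of non-irreducible high-dimensional graph manifolds. The proof uses random walks in place of asymptotic cones, and it also gives rigidity for coarse embeddings.

## 1. Introduction

### Previous results

Kapovich and Leeb [KL] proved that quasi-isometries preserve the geometric decomposition of a non-geometric 3-manifold. To my knowledge, the strongest extensions are the following.

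* Margolis and Nguyen [MN] treat *extended admissible groups*. Edge groups are virtually $\mathbb Z^2$. Vertex groups are either $\mathbb Z$-by-hyperbolic (type $\mathcal S$), or hyperbolic relative to virtually $\mathbb Z^2$ subgroups with no peripheral splitting (type $\mathcal H$). Adjacent $\mathbb Z$ fibres intersect trivially. They show that quasi-isometries preserve the splitting and deduce that the class is quasi-isometrically rigid. See [N] for later work showing flexibility within this class.
* Frigerio, Lafont and Sisto [FLS] treat graph manifolds of any dimension, whose pieces are products of a cusped hyperbolic manifold and a torus. They assume that no hyperbolic factor is a surface and that the manifold is *irreducible*, meaning that adjacent fibre subgroups intersect trivially.

Both proofs rely on transverse fibres and undistorted, virtually abelian edge groups. Other general methods require two-ended edge groups [P], coarse Poincaré duality vertex groups [MSW], or vertex groups that cannot be separated by sets of small growth (see [BGT]).

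### Definitions

For subsets of a metric space, write $A\preceq B$ if $A$ lies in a bounded neighbourhood of $B$. Write $A\approx B$ if also $B\preceq A$. For subgroups of a finitely generated group, $A\preceq B$ means $[A:A\cap B]<\infty$.

A subgroup $P$ *coarsely separates* a finitely generated group $V$ if there is a partition $V=V_+\sqcup V_-$, with $V_\pm\not\preceq P$, such that all Cayley edges between the parts lie in a bounded neighbourhood of $P$.

If $F$ is a commensurated subgroup of $V$, the graph $V/F$ has the left cosets as vertices. Two cosets are adjacent if they contain adjacent elements. This graph is connected, locally finite and vertex-transitive. For normal $F$ it is a Cayley graph of the quotient.

**Definition.** A *fibred splitting* of a finitely generated group $G$ is an action on a tree $T$, with at least one edge, no inversions and finite quotient, satisfying the following.

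* **(F1)** Edge groups are finitely generated, virtually nilpotent, and at most polynomially distorted in $G$.
* **(F2)** Each vertex group $G_v$ has a commensurated subgroup $F_v$, the *fibre*. For distinct edges $e,e'$ at $v$, the group $G_e\cap G_{e'}$ is commensurable with $F_v$ and has infinite index in $G_e$. The *base* $G_v/F_v$ is a non-amenable graph that coarsely embeds in a hyperbolic graph of bounded degree.
* **(F3)** If $e=[v,w]$, $F_v$ is infinite and $F_v\preceq F_w$, then $F_w\not\preceq F_v$ and $G_e$ does not coarsely separate $G_v$.
* **(F4)** If $F_v$ is finite, then $G_v$ is hyperbolic relative to one-ended virtually nilpotent subgroups. These include the incident edge groups, and none coarsely separates $G_v$.

Conditions (F3) and (F4) are vacuous if no fibre is virtually contained in an adjacent one. Some such condition is necessary. Cutting (closed hyperbolic surface)$\times S^1$ along a vertical torus gives a splitting that satisfies (F1) and (F2) but is not even preserved by automorphisms.

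### Results

Let $X$ be the tree of spaces of $(G,T)$, with vertex spaces $X_v$ and *walls* $X_e$ (see §2).

**Theorem A.** *Let $(G,T)$ and $(G',T')$ be fibred splittings, and let $f\colon X\to X'$ be a quasi-isometry. There is a unique isomorphism $f_*\colon T\to T'$ such that $f(X_a)\approx X'_{f_*a}$ for every vertex or edge $a$. The Hausdorff distances are bounded in terms of $X$, $X'$ and the constants of $f$.*

**Theorem B.** *Let $(G,T)$ be a fibred splitting. Every finitely generated group quasi-isometric to $G$ has a subgroup of index at most two with a fibred splitting on the same tree $T$. Its vertex groups, edge groups, fibres and bases are quasi-isometric to the corresponding ones of $G$.*

**Theorem C.** *The following splittings are fibred.*

1. *The splitting of any extended admissible group.*
2. *The splitting of any extended graph manifold $M$ in the sense of [FLS] (so surface pieces are allowed), provided that it has an internal wall, no gluing identifies two nontrivial fibre subgroups, and its internal walls are at most polynomially distorted.*

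*The distortion condition in (2) holds if $M$ is irreducible, if $\pi_1M$ is CAT(0), or if the underlying graph is a tree. It also holds if no nontrivial element stays in the fibres along any sufficiently long non-backtracking path of that graph.*

Thus Theorem A contains the theorems on preservation of pieces in [MN] and [FLS]. It removes transversality, which is often impossible to arrange: two adjacent surface pieces are never transverse in dimension at least four.

It also allows non-abelian walls. Let $Q_i$ be hyperbolic relative to a proper, infinite, finitely generated nilpotent subgroup $N_i$. Then
$$(Q_1\times N_2)*_{N_1\times N_2}(N_1\times Q_2)$$
is fibred. Its edge group is undistorted, as one sees by mapping to $Q_1\times Q_2$.

A map between bounded-degree graphs is *$K$-regular* if it is $K$-Lipschitz and at most $K$-to-one. Coarse embeddings are regular. Call $(V,F)$ a *source pair* if $V$ is finitely generated, $F$ is a finitely generated, commensurated, at most polynomially distorted subgroup, and $V/F$ is non-amenable.

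**Theorem D.** *Let $(G,T)$ satisfy (F1) and (F2), and let $(V,F)$ be a source pair. Suppose that for no edge $[v,w]$ is there a regular map $F\to F_v\cap F_w$. Then every $K$-regular map $\phi\colon V\to X$ has image in the $D$-neighbourhood of one vertex space $X_v$, and $\phi(F)\preceq F_v$. Here $D$ depends only on $K$, $(V,F)$ and $X$.*

For example, every coarse embedding of (non-abelian free group)$\times\mathbb Z$ into an extended admissible group lies near a single piece of type $\mathcal S$ and sends $\mathbb Z$ near a fibre. This appears to be new even for 3-manifold groups. For regular maps between products of a hyperbolic and a nilpotent group, Hume, Mackay and Tessera [HMT] proved that the growth degree of the nilpotent factor cannot decrease.

We do not treat superpolynomially distorted walls, or adjacent infinite fibres that are commensurable.

### Method

A random walk on $V/F$ spreads out exponentially, whereas walls grow polynomially. So the image of the walk eventually stays on one side of each wall. If both sides have positive probability, we show that $\phi(F)$ lies near both adjacent fibres.

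Comparing growth with that of separating sets is in the spirit of [BGT]. The summability argument in Lemma 4 is modelled on Karlsson's work on Floyd boundaries [K]. The use of a fibre-invariant limit echoes an argument of Adams [A].

## 2. Preliminaries

We use the following known facts. Conjugates of peripheral subgroups are also called peripheral.

* **Coarse intersections.** For subgroups $A,B$ of a finitely generated group, $N_r(A)\cap N_r(B)\preceq A\cap B$ [MSW, §2].
* **Nilpotent groups.** Subgroups of a finitely generated virtually nilpotent group are finitely generated and at most polynomially distorted [O1]. Those of infinite index have strictly smaller growth degree. Virtual nilpotence is a quasi-isometry invariant, by Gromov's theorem.
* **Relative hyperbolicity.** Peripheral subgroups are undistorted and form an almost malnormal family [O2]. A one-ended virtually nilpotent group is not relatively hyperbolic. Hence any quasi-isometrically embedded copy of it in a relatively hyperbolic group lies near a peripheral subgroup [BDM, Theorem 4.1]. Being hyperbolic relative to such groups is a quasi-isometry invariant [BDM, Theorem 4.8].
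* **Random walks.** On a connected non-amenable graph of constant finite degree, simple random walk satisfies $\mathbb P(y_t=y)\le\rho^t$ for some $\rho<1$ [W, §10].

Let $(G,T)$ satisfy (F1) and (F2). Vertex groups are finitely generated, because $G$ and the edge groups are.

The *tree of spaces* $X$ is a connected graph on whose vertices $G$ acts freely, with finite quotient graph. It contains a Cayley graph $X_v$ of $G_v$ for each vertex $v$. For each edge $e=[v,w]$, one $G_e$-orbit of edges joins $X_v$ to $X_w$, and their endpoints form the wall $X_e$. We identify $G$ with an orbit in $X$, so that $X_a\approx G_a$.

For an oriented edge $e$, the *half-space* $H_e$ is the union of the vertex spaces on the side to which $e$ points. Every path from $H_e$ to $H_{\bar e}$ meets $X_e$.

By (F1), there are constants $C,p$ such that, for all $e$, $x$ and $R\ge1$,
$$|X_e\cap B(x,R)|\le CR^p. \tag{2.1}$$
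Since $F_v\preceq G_e$ for an edge $e$ at $v$, a bound of the same form holds for the cosets of $F_v$. Also, $(G_v,F_v)$ is a source pair. Finally, vertex groups have exponential growth, so $X_v\preceq X_u$ implies $u=v$.

## 3. Random walks and walls

In this section $(G,T)$ satisfies (F1) and (F2), $(V,F)$ is a source pair, and $\phi\colon V\to X$ is $K$-regular. Choose generators of $V$ that include generators of $F$.

Adjacent cosets of $F$ are at Hausdorff distance at most some $\lambda\ge1$. A *lift* of a path $(y_t)$ in $V/F$ is a sequence $x_t\in y_t$ with $d(x_t,x_{t+1})\le\lambda$. There is a lift starting at any point of $y_0$.

By polynomial distortion we can fix $m$ with the following property.

> **(J)** For $t\ge2$, any two points of $B(x,2\lambda t)$ in the same coset are joined by a path of length at most $t^m$ that stays in this coset and in $B(x,t^m)$.

For $M\ge 2$, call $h\colon V\to[0,\infty]$ *$M$-sparse* if, for all $s\geq 0$, every ball of radius $R\ge1$ contains at most $M^{s+1}R^M$ points with $h\le s$.

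**Lemma 1.** *For each $M$ there is $c>0$, and then for each $\varepsilon>0$ there is $\tau\ge2$, with the following property. If $h$ is $M$-sparse and $x\in V$, then with probability at least $1-\varepsilon$ the simple random walk $(y_t)$ from $xF$ satisfies*
$$\mathcal E(h,x,\tau):\qquad h>ct\ \text{ on }\ y_t\cap B(x,t^m)\quad\text{for all }t\ge\tau .$$

*Proof.* At most $M^{ct+1}t^{mM}$ cosets violate the condition at time $t$. So the probability of failure is at most $\sum_{t\ge\tau}M^{ct+1}t^{mM}\rho^t$. Choose $c$ with $M^c\rho<1$, and then take $\tau$ large. ∎

Put $h_e(x)=d(\phi(x),X_e)$. If $\Delta$ bounds the degree of $X$, then by (2.1) a ball of radius $R$ contains at most $K\Delta^{s+1}C(KR+s)^p$ points with $h_e\le s$. So the functions $h_e$ are uniformly sparse. Let $c$ and $\tau(\varepsilon)$ be given for them by Lemma 1, with $\tau(\varepsilon)$ enlarged so that $c\tau(\varepsilon)>K\lambda$.

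Suppose that $\mathcal E(h_e,x,\tau(\varepsilon))$ holds, and let $(x_t)$ be a lift from $x$. For $t\ge\tau(\varepsilon)$, the step from $\phi(x_t)$ to $\phi(x_{t+1})$ is too short to reach $X_e$. So all these points lie on one side of the wall.

Let $(x'_t)$ be any other lift of the same path. For large $n$, both $x_n$ and $x'_n$ lie in $B(x,2\lambda n)$. By (J) they are joined by a path
$$\sigma_n\subset y_n\cap B(x,n^m)\quad\text{of length at most }n^m. \tag{3.1}$$
We have $h_e>cn$ on $\sigma_n$, so $\phi(\sigma_n)$ lies on that same side.

Thus almost every walk *ends* in $H_e$ or in $H_{\bar e}$, independently of the lift. Let $\eta_y(e)$ be the probability that the walk from $y$ ends in $H_e$. Then $\eta_y(e)+\eta_y(\bar e)=1$. By the Markov property $y\mapsto\eta_y(e)$ is harmonic, so it is either identically zero or everywhere positive. We say that $e$ is *crossed* if $\eta(e)$ and $\eta(\bar e)$ are both positive.

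**Lemma 2.** *If $\eta_{xF}(e)>\varepsilon$, then $d(\phi(x),H_e)\le D(\varepsilon):=K\lambda\tau(\varepsilon)$. In particular, if $e$ is crossed then $\phi(F)\preceq X_e$.*

*Proof.* Some walk from $xF$ ends in $H_e$ and satisfies $\mathcal E(h_e,x,\tau(\varepsilon))$. Its lift from $x$ has $\phi(x_{\tau(\varepsilon)})\in H_e$. If $e$ is crossed, apply this to $e$ and $\bar e$ with a single $\varepsilon$, for all $x\in F$. ∎

We will use the following observation twice. If $z\notin X_v$, exactly one edge $e$ pointing to $v$ has $z\notin H_e$, and for this edge
$$d(z,X_v)=d(z,H_e). \tag{3.2}$$

**Lemma 3.** *If no edge is crossed, there is a vertex $v$ such that $\eta(e)\equiv1$ for all edges $e$ pointing to $v$. Moreover, $\phi(V)\subset N_{D(1/2)}(X_v)$.*

*Proof.* Orient each edge so that $\eta(e)\equiv 1$. By Lemma 2, $\phi(V)$ lies within $D(1/2)$ of each corresponding half-space. Along an infinite directed ray these half-spaces would leave every bounded set, so there is no such ray. Hence some vertex $v$ has no outgoing edge. Now apply (3.2). ∎

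Next we recall a standard inequality. For a hyperbolic graph $Z$ there is $\theta>0$ such that, if $z_0,\dots,z_N$ has steps of length at most $L$ and $u$ lies on a geodesic $[z_0,z_N]$, then
$$\sum_i \exp(-\theta d(u,z_i))\ \ge\ \beta:=\tfrac12\exp(-\theta L). \tag{3.3}$$
To see this, put $\varrho(z,z')=\exp(-\theta(z|z')_u)$. For small $\theta$, hyperbolicity gives
$$\varrho(z,z''')\le2\max\{\varrho(z,z'),\varrho(z',z''),\varrho(z'',z''')\}.$$
Cut the chain at the step where the partial sums of $\varrho(z_i,z_{i+1})$ pass half their total. Induction gives $\varrho(z_0,z_N)\le2\sum\varrho(z_i,z_{i+1})$. Finally, $\varrho(z_0,z_N)=1$ and $(z_i|z_{i+1})_u\ge d(u,z_i)-L$.

**Lemma 4.** *Let $e_0$ point to $v$. Suppose that $\eta(e_0)>0$, and that $\eta(e)\equiv1$ for all other edges $e$ pointing to $v$. Then $\phi(F)\preceq F_v$.*

*Proof.* Set
$$\alpha=\eta_F(e_0),\qquad\tau_0=\tau(\alpha/5),\qquad r=\max\{D(1/2),K\lambda\tau_0\},$$
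and let $V_0=\phi^{-1}(N_r(X_v))$. By Lemma 2 and (3.2),
$$d(\phi(x),H_{e_0})\le r\quad\Longrightarrow\quad x\in V_0. \tag{3.4}$$
In particular $F\subset V_0$, again by Lemma 2.

Let $G_v/F_v\to Z$ be a coarse embedding as in (F2). Define
$$\psi\colon V_0\xrightarrow{\ \phi\ }N_r(X_v)\longrightarrow X_v\cong G_v\longrightarrow G_v/F_v\longrightarrow Z,$$
where the second map chooses a nearest point. Since $X_v$ is coarsely embedded in $X$, there is $L$ such that $d(\psi x,\psi x')\le L$ whenever $d(x,x')\le\lambda$.

For a vertex $u$ of $Z$, let $h_u=d(\psi(\cdot),u)$ on $V_0$ and $h_u=\infty$ elsewhere. The ball $B_Z(u,s)$ has at most exponentially many vertices, each the image of boundedly many cosets of $F_v$. These cosets have uniform polynomial growth in $X$. So the functions $h_u$ are sparse, uniformly in $u$. Apply Lemma 1 to them with $\varepsilon=\alpha/5$, obtaining $c'$ and $\tau_1$. Enlarge $\tau_1$ so that $\sum_{t\ge\tau_1}\exp(-\theta c't)\le\beta/4$.

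Take $a,a'\in F$ and put $R=\lfloor d(\psi a,\psi a')/2\rfloor$. Choose a vertex $u\in[\psi a,\psi a']$ at distance at least $R$ from both ends. Since $\alpha>4\alpha/5$, some walk from $F$ ends in $H_{e_0}$ and satisfies all four events
$$\mathcal E(h_{e_0},a,\tau_0),\quad\mathcal E(h_{e_0},a',\tau_0),\quad\mathcal E(h_u,a,\tau_1),\quad\mathcal E(h_u,a',\tau_1).$$
Let $(a_t)$ and $(a'_t)$ be its lifts from $a$ and $a'$. For large $n$, form the chain
$$a_0,\dots,a_n,\ \sigma_n,\ a'_n,\dots,a'_0,$$
with $\sigma_n$ as in (3.1).

The map $\phi$ sends $\sigma_n$, and all $a_t,a'_t$ with $t\ge\tau_0$, into $H_{e_0}$. It sends the remaining points within $K\lambda\tau_0$ of $H_{e_0}$. By (3.4) the whole chain lies in $V_0$. Applying (3.3) to its image under $\psi$ gives
$$\beta\le2\tau_1\exp(-\theta(R-L\tau_1))+\beta/2+(n^m+1)\exp(-\theta c'n).$$
The three terms account for the times $t<\tau_1$, the times $t\ge\tau_1$, and $\sigma_n$.

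Letting $n\to\infty$ bounds $R$ independently of $a$ and $a'$. Hence $\psi(F)$ is bounded, so $\phi(F)$ lies near finitely many cosets of $F_v$ in $G_v$. Each of these is at finite Hausdorff distance from $F_v$. ∎

**Lemma 5.** *If $e_0=[v,w]$ is crossed, then $\phi(F)\preceq F_v\cap F_w$.*

*Proof.* Orient $e_0$ towards $v$. Every other edge $e$ pointing to $v$ has $H_e\supset H_{\bar e_0}$, so $\eta(e)>0$. If one such $e$ is crossed, Lemma 2 gives $\phi(F)\preceq G_e\cap G_{e_0}\approx F_v$. Otherwise Lemma 4 gives $\phi(F)\preceq F_v$. By symmetry, $\phi(F)\preceq F_w$. ∎

**Proof of Theorem D.** If an edge $[v,w]$ were crossed, Lemma 5 and a nearest-point map would give a regular map $F\to F_v\cap F_w$. So no edge is crossed, and Lemmas 3 and 4 apply. ∎

We need one more consequence of crossing.

**Lemma 6.** *Suppose that $e$ is crossed and $\phi^{-1}(N_K(X_e))\preceq P$, where $P\le V$ is finitely generated, virtually nilpotent and at most polynomially distorted. Then $P$ coarsely separates $V$.*

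*Proof.* Partition $V$ into $\phi^{-1}(H_e)$ and $\phi^{-1}(H_{\bar e})$. Edges between the parts lie near $P$. The function $d(\cdot,P)$ is sparse, so by Lemma 1 it almost surely tends to infinity along a lift. Each part contains the tail of the lift with positive probability. Thus neither part lies near $P$. ∎

## 4. Proof of Theorem A

Let $g$ be a quasi-inverse of $f$. Define the *rank* of a vertex to be the growth degree of its fibre. We prove the following by descending induction on $k$, for $f$ and $g$ simultaneously.

> For each vertex $v$ of rank $k$ there is a vertex $v'$ of rank $k$ such that $f(X_v)$ is at uniformly bounded Hausdorff distance from $X'_{v'}$, and $f(F_v)\approx F_{v'}$.

The statement is vacuous for large $k$. Assume it for ranks greater than $k$, and let $v$ have rank $k$. The restriction $\phi=f|_{X_v}$ is a regular map from the source pair $(G_v,F_v)$, with constant independent of $v$.

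We claim that $\phi$ crosses no edge. Suppose it crosses $e'=[v',w']$. By Lemma 5,
$$f(F_v)\preceq F_{v'}\cap F_{w'}. \tag{4.1}$$

**Case 1: an endpoint of $e'$, say $v'$, has rank greater than $k$.** By induction there is $u\ne v$ with $f(X_u)\approx X'_{v'}$ and $f(F_u)\approx F_{v'}$. By (4.1), $F_v\preceq F_u$.

Let $e=[v,w]$ be the first edge from $v$ to $u$. Then $F_v\preceq F_w$. This is clear if $w=u$. Otherwise, with $e_2$ the second edge,
$$F_v\preceq G_v\cap G_u\le G_e\cap G_{e_2}\approx F_w.$$
So by (F3) or (F4), $G_e$ does not coarsely separate $G_v$.

On the other hand, the $\phi$-preimage of any neighbourhood of $X'_{e'}$ lies in $X_v$ and near $X_u$. It therefore lies near $G_e$. This contradicts Lemma 6.

**Case 2: both endpoints have rank at most $k$.** Regular maps cannot decrease growth degree, so by (4.1) the group $F_{v'}\cap F_{w'}$ has degree at least $k$. Hence $F_{v'}$ and $F_{w'}$ are commensurable and of degree $k$. By (F3) they are finite, so $k=0$.

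By (F4) and Dahmani's combination theorem [D, Theorem 0.1], $G$ is hyperbolic relative to the following subgroups:

* the stabilisers of the components of the subforest of $T$ spanned by the vertices with infinite fibre;
* the peripheral subgroups of the vertex groups with finite fibre, except the stabilisers of edges leading to that subforest.

The same holds for $G'$. In particular $G'_{e'}$ is peripheral in $G'$, so it is undistorted. It is also one-ended and virtually nilpotent. By §2, $g(X'_{e'})\preceq P$ for some peripheral subgroup $P$ of $G$.

Either $P$ is peripheral in $G_v$, or $P$ preserves a subtree not containing $v$. In the second case $P\cap G_v$ fixes an edge at $v$. In both cases $P\cap G_v$ lies in a peripheral subgroup of $G_v$. By Lemma 6 that subgroup coarsely separates $G_v$, contradicting (F4).

This proves the claim. Lemmas 3 and 4 now give a vertex $v'$ with
$$f(X_v)\subset N_D(X'_{v'}),\qquad f(F_v)\preceq F_{v'}.$$
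The constant $D$ is uniform, since there are finitely many orbits of vertices. The rank of $v'$ is at least $k$. If it were larger, induction would give $X_v\preceq X_u$ with $u\ne v$, which is impossible. So $v'$ has rank $k$.

The same argument, applied to $g$ and $v'$, gives $u$ with $g(X'_{v'})\subset N_D(X_u)$ and $g(F_{v'})\preceq F_u$. Then $X_v\preceq X_u$, so $u=v$. This completes the induction.

We obtain a bijection $f_*$ of vertex sets. It is unique, because distinct vertex spaces are at infinite Hausdorff distance.

Distinct vertices $u,w$ are adjacent if and only if no third vertex $x$ satisfies $G_u\cap G_w\preceq G_x$. Indeed, for non-adjacent vertices any $x$ between them has this property. For an edge $e=[u,w]$, such an $x$ would force a finite-index subgroup of $G_e$ to fix an adjacent edge, contrary to (F2). Quasi-isometries preserve coarse intersections, so $f_*$ is a tree isomorphism.

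Finally, for $e=[u,w]$ and $r\ge 1$ we have
$$X_e\subset N_r(X_u)\cap N_r(X_w)\subset N_r(X_e).$$
This gives the uniform bound for walls. ∎

## 5. Proof of Theorem B

Let $q\colon X\to\Lambda$ be a quasi-isometry to a finitely generated group. Conjugating the left translations of $\Lambda$ by $q$ gives uniform quasi-isometries of $X$. By Theorem A and its uniqueness clause, these define an action of $\Lambda$ on $T$. Replace $\Lambda$ by the subgroup of index at most two that preserves the bipartition of $T$, and adjust $q$ by a bounded amount. There are now no inversions.

Put $S_a=q(X_a)$. Then $hS_a$ is uniformly Hausdorff close to $S_{ha}$ for $h\in\Lambda$. Each bounded subset of $\Lambda$ meets only finitely many of the sets $S_a$.

If $h\in S_a$, then $S_{h^{-1}a}$ meets a fixed ball about $1$, so $h^{-1}a$ belongs to a fixed finite set. Hence $\Lambda\backslash T$ is finite, and $S_a$ lies in finitely many right cosets of $\Lambda_a$. Conversely, a $\Lambda_a$-orbit of a point of $S_a$ stays near $S_a$. Thus
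$$\Lambda_a\approx q(X_a)\quad\text{for every vertex or edge }a.$$
So $\Lambda_a$ is coarsely connected, and hence finitely generated. The map $q$ induces a coarse equivalence $G_a\to\Lambda_a$, which is a quasi-isometry for the word metrics.

**(F1).** By Gromov's theorem $\Lambda_e$ is virtually nilpotent. Its distortion is equivalent to that of $G_e$.

**(F2).** For distinct edges $e,e'$ at $v$ we have $\Lambda_e\cap\Lambda_{e'}\approx q(F_v)$. Let $\Phi_v$ be one of these intersections. They are all commensurable, so $\Phi_v$ is commensurated in $\Lambda_v$, and it is quasi-isometric to $F_v$. The infinite-index condition holds because $q$ preserves $\preceq$.

To compare the bases, call $N_r(X_e)\cap N_r(X_{e'})$, for distinct edges at $v$, an *$r$-junction*. For fixed $r$, the pairs of edges with nonempty junction form finitely many $G_v$-orbits. Hence every $r$-junction lies in a uniform neighbourhood of a coset of $F_v$. Conversely, for a fixed large $r$, every coset of $F_v$ in $G_v$ lies in an $r$-junction.

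The same two statements hold in $\Lambda$ for the sets $S_e$ and the cosets of $\Phi_v$, by the local finiteness above. The map $q$ and its quasi-inverse send $r$-junctions into $r'$-junctions, with $r'$ depending only on $r$. So they send cosets uniformly near cosets. They therefore induce mutually quasi-inverse, coarsely Lipschitz maps between $G_v/F_v$ and $\Lambda_v/\Phi_v$. Both conditions on the base are quasi-isometry invariant.

**(F3).** The relation $\preceq$ and coarse separation are preserved by $q$.

**(F4).** If $F_v$ is finite, then by §2 the group $\Lambda_v$ is hyperbolic relative to one-ended virtually nilpotent subgroups. Applying §2 to $q$ and to its quasi-inverse matches the peripheral subgroups of $G_v$ and $\Lambda_v$ up to finite Hausdorff distance. So none coarsely separates $\Lambda_v$, and each incident $\Lambda_e$ is commensurable with a peripheral subgroup $P$. Almost malnormality gives $\Lambda_e\le P$. Every element of $P$ commensurates $\Lambda_e$, so it fixes $e$ by (F2). Thus $\Lambda_e=P$. ∎

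## 6. Verifying the hypotheses

Call a finite graph of finitely generated groups, with at least one edge, *toral* if each $G_v$ has a normal subgroup $A_v\cong\mathbb Z^{k_v}$, with $k_v\ge0$, such that:

* $G_v$ acts on $A_v$ through a finite group;
* $Q_v=G_v/A_v$ is hyperbolic relative to proper infinite subgroups whose preimages in $G_v$ are virtually abelian;
* the stabilisers of distinct edges of $T$ at $v$ are the preimages of distinct peripheral subgroups.

We choose the $A_v$ equivariantly. A toral splitting satisfies (F2) with $F_v=A_v$. Indeed, almost malnormality gives the condition on intersections, and $Q_v$ contains a non-abelian free group. By Dahmani and Yaman [DY], a group hyperbolic relative to virtually nilpotent subgroups acts properly on a hyperbolic space of bounded geometry. This gives the coarse embedding.

**Proposition 7.** *A toral splitting satisfies (F1) in each of the following cases.*

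* *(a) $A_v\cap A_w=1$ for all adjacent $v,w$.*
* *(b) Edge groups are abelian, each $A_v$ is central in $G_v$, and there is $\kappa$ such that $\bigcap_{v\in I}A_v=1$ for every segment $I\subset T$ of length $\kappa$ that projects to a non-backtracking path in $\Gamma=G\backslash T$.*

*Proof.* Choose, $G$-equivariantly, Euclidean spaces $E_e$ with proper cocompact $G_e$-actions. Choose equivariant maps $\iota_e\colon X_e\to E_e$ that agree at the two ends of each edge of $X$ over $e$. Let $U_e$ be the space of translations of $E_e$.

For an endpoint $v$ of $e$, the group $A_v$ commutes with a lattice of translations, so it acts by translations. Thus $U_v=A_v\otimes\mathbb R$ embeds in $U_e$. Give the spaces $U_v$ invariant norms, and write $\pi\colon U_e\to U_v$ for orthogonal projection. Below, $C$ denotes uniform constants.

**Step 1: an estimate in one vertex space.** Consider a loop of $N$ steps in $X_v$, each step being an edge or a jump between two points of a specified wall. Let $\zeta_e\in U_e$ be the sum of the $\iota_e$-displacements of the jumps along $X_e$. We claim that
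$$\Big|\sum_e\pi\zeta_e\Big|+\sum_e|\zeta_e-\pi\zeta_e|\le CN. \tag{6.1}$$

Identify $X_v$ with $G_v$, so that walls become preimages of peripheral cosets of $Q_v$. Treat the preimages of any remaining peripheral cosets as extra walls, with their own Euclidean spaces.

Given a loop $\gamma$ in the relative Cayley graph of $Q_v$, lift its vertices arbitrarily to $x_0,\dots,x_N=x_0$ in $G_v$. Define
$$\Theta(\gamma)\in U_v\oplus\bigoplus_e U_e/U_v,$$
with the sum norm, by adding the following contributions.

* A step labelled by a generator $s$ has $x_{j+1}=a\,x_js$ with $a\in A_v$. It contributes $a\in U_v$.
* A jump along $e$ with displacement $\delta$ contributes $\pi\delta\in U_v$ and the class of $\delta$ in $U_e/U_v$.

Replacing $x_j$ by $ax_j$ adds $a$ to one contribution and subtracts it from the next. So $\Theta(\gamma)$ does not depend on the lifts. It is additive under concatenation. It is unchanged by cancelling backtracks and by merging consecutive jumps in one coset. Its norm is invariant under translation.

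The group $Q_v$ has a finite relative presentation with linear relative Dehn function [O2]. So, up to the moves just listed, $\gamma$ is a product of at most $CN$ conjugates of finitely many relators. Hence $|\Theta(\gamma)|\le CN$. Using the original loop as the lift gives (6.1).

**Step 2: an estimate along rays.** For any geodesic ray $v_0,v_1,\dots$ in $T$ and any finitely supported sequence $u_j\in U_{v_j}$, we claim that
$$|u_0|\le C\sum_j|u_j-u_{j+1}|, \tag{6.2}$$
where each difference is taken in $U_{[v_j,v_{j+1}]}$.

In case (a) we have $U_{v_0}\cap U_{v_1}=0$, and there are finitely many orbits of edges. So the first term suffices.

In case (b), stabilisers act trivially on the spaces $U_v$ and $U_e$. These spaces and their inclusions therefore descend to $\Gamma$ and lift to its universal cover $\widetilde\Gamma$. The ray projects to a walk in $\Gamma$, which lifts to a walk $(\tilde v_j)$ in $\widetilde\Gamma$.

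Let $B$ be the ball of radius $\kappa$ about $\tilde v_0$, a finite tree. Amalgamate the spaces $U_e$ over $B$ along the spaces $U_v$. This gives a finite-dimensional space $U_B$ containing them all, on which we fix a norm. There are finitely many cases, up to deck transformations. By hypothesis, and since all subspaces involved are rational, $U_{\tilde v_0}\cap U_w=0$ in $U_B$ whenever $d(\tilde v_0,w)=\kappa$.

Let $N$ be the first time at which $u_N=0$ or $d(\tilde v_0,\tilde v_N)=\kappa$. In either case $|u_0|\le C|u_0-u_N|$ in $U_B$. The triangle inequality gives (6.2).

**Step 3: summing up.** Let $\gamma$ be a path in $H_e$ with endpoints in $X_e$. Consider $e$ and the edges beyond it, all oriented away from the initial vertex of $e$. For such an edge $b$, let $n_b$ count the vertices of $\gamma$ in $H_b$, with multiplicity. Let $\xi_b\in U_b$ be the total displacement of the maximal subpaths of $\gamma$ in $H_b$. Let $\ell_v$ count the vertices of $\gamma$ in $X_v$.

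Suppose $b$ points to $v$, and let $b'$ range over its *children*, the other edges at $v$. In each maximal subpath in $H_b$, replace the excursions out of $X_v$ by jumps, and close up with a jump along $b$. This gives loops in $X_v$ of total length $\ell_v$. By (6.1),
$$\Big|\pi\xi_b-\sum_{b'}\pi\xi_{b'}\Big|+|\xi_b-\pi\xi_b|+\sum_{b'}|\xi_{b'}-\pi\xi_{b'}|\le C\ell_v. \tag{6.3}$$

Start at $b_0=b$, and let $b_{j+1}$ be a child of $b_j$ maximising $n_{b_{j+1}}$. Call all other children of the edges $b_j$ *light*. Let $v_j$ be the vertex to which $b_j$ points, and put $u_j=\pi\xi_{b_j}\in U_{v_j}$. By (6.3),
$$|u_j-u_{j+1}|\le C\Big(\ell_{v_j}+\ell_{v_{j+1}}+\sum_{b'\text{ light child of }b_j}|\xi_{b'}|\Big).$$
Together with (6.2) and (6.3), this gives a uniform $C_1$ with
$$|\xi_b|\le C_1\Big(n_b+\sum_{b'\text{ light}}|\xi_{b'}|\Big).$$

Light edges satisfy $n_{b'}\le n_b/2$. Their half-spaces are disjoint, so $\sum n_{b'}\le n_b$. Choose $p\ge 1$ with $C_12^{1-p}\le1/2$. Induction on $n_b$ gives
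$$|\xi_b|\le C_1n_b+2C_1^2\,n_b(n_b/2)^{p-1}\le2C_1n_b^{\,p}.$$

A geodesic between points $x,x'\in X_e$ splits into such paths on the two sides of the wall, together with edges over $e$, which have zero displacement. Hence $|\iota_e(x)-\iota_e(x')|\le2C_1(d(x,x')+1)^p$. This is (F1). ∎

**Lemma 8.** *Let $Q$ be hyperbolic relative to one-ended subgroups, with Bowditch boundary connected and without cut points. Then no peripheral subgroup $P$ coarsely separates $Q$. If $Q=V/A$ with $V$ and $A$ finitely generated, then the preimage of $P$ does not coarsely separate $V$.*

*Proof.* Suppose that $Q=Q_+\sqcup Q_-$ is a separating partition whose connecting edges lie in $N_r(P)$. Every other peripheral coset meets $N_r(P)$ in a set of uniformly bounded diameter [DS, Theorem 4.1]. By one-endedness, the part of such a coset outside $N_{r'}(P)$ lies on one side, for a uniform $r'$.

In the cusped space, assign the positive-depth vertices of each such coset's horoball to that side. Assign those of the horoball $\mathcal B$ over $P$ to either side. All edges between the two sides now lie in $N_{r'+1}(\mathcal B)$. This set is quasiconvex and has a single limit point $\omega$.

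Every boundary point other than $\omega$ therefore has a neighbourhood whose vertices all lie on one side. This partitions the complement of $\omega$ in the boundary into two open sets.

Both are nonempty. Take $x\in Q_\pm$ far from $P$, and hence far from $\mathcal B$. Translating a fixed geodesic line that meets $Q$, we get a geodesic line through $x$. By quasiconvexity, one half of this line avoids $N_{r'+1}(\mathcal B)$ and does not converge to $\omega$. Its endpoint lies on the side of $x$. So $\omega$ is a cut point, a contradiction.

For the last statement, choose generators so that the cosets of $A$ are connected. A separating partition of $V$ is then constant on each coset far from the preimage of $P$, so it descends to a separating partition of $Q$. ∎

**Proof of Theorem C.**

(1) Take $A_v$ to be the infinite cyclic kernel at vertices of type $\mathcal S$, and trivial at vertices of type $\mathcal H$. By [MN, §2.5], the splitting is toral and satisfies Proposition 7(a). Condition (F3) is vacuous.

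A vertex group of type $\mathcal H$ does not split, relative to its peripheral subgroups, over a finite or parabolic subgroup. (As in the proofs of [MN, §4], finite subgroups are included in this condition.) Its Bowditch boundary is therefore connected [B, Proposition 10.1] and has no cut point [DH, Theorem 1.1]. Lemma 8 gives (F4).

(2) Let $n=\dim M\ge3$. The vertex groups are $\pi_1N_v\times\mathbb Z^{n-n_v}$, where $N_v$ is a finite-volume hyperbolic $n_v$-manifold with toric cusps and $n_v\ge2$. The splitting is toral, so (F2) holds. Condition (F1) holds by assumption.

Fibres are direct summands of the edge groups. So adjacent commensurable fibres are equal, and hence trivial by hypothesis. If $F_v$ is trivial or properly contained in an adjacent fibre, then $n_v\ge3$. In that case the cusp groups of $N_v$ are one-ended and the Bowditch boundary is $S^{n_v-1}$. Lemma 8 gives (F3) and (F4).

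It remains to check the criteria for distortion. Irreducibility is Proposition 7(a). The condition on non-backtracking paths is Proposition 7(b), which holds vacuously when the underlying graph is a tree. In a CAT(0) group, finitely generated abelian subgroups are undistorted by the Flat Torus Theorem [BH, II.7]. ∎
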